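\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ad}{\mathbb A}
\newcommand{\calO}{\mathcal O}
\newcommand{\calU}{\mathcal U}
\newcommand{\calX}{\mathcal X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bt}{\mathbf t}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sumA}{\sideset{}{^A}\sum}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
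\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}

\title{Counting cubic points on quadric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Manin--Peyre conjecture, together with equidistribution, for the Hilbert scheme of three points on every smooth quadric surface over $\Q$. In particular, we count pairs of cubic numbers of bounded height which generate the same field.

Half of the points lie over fields that are too large for the usual lattice point count in a single field. We count them on average, using binary cubic forms and Hecke correspondences. We also show that Schanuel's formula holds in mean square over cubic fields at heights just above the fourth root of the discriminant, the smallest scale at which generators exist.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

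By Northcott's theorem, a projective variety has finitely many points of given degree and bounded height. On a del Pezzo surface $X$ there is a precise prediction for their number. A closed point of degree $n$ on $X$ is a rational point of $\Hilb^nX$, and this variety is smooth with big and nef anticanonical class. It is therefore subject to the following conjecture \cite{FMT,Peyre,Peyre03}.

\begin{conj}[Manin--Peyre]\label{conj}
Let $V/\Q$ be a smooth weak Fano variety with Zariski dense rational points, and let $H$ be an anticanonical height. There is a set $\calU\subseteq V(\Q)$ with thin complement such that
\[
\#\{Z\in\calU: H(Z)\le B\}\sim\alpha(V)\beta(V)\tau(V)\,B(\log B)^{\rk\Pic V-1}.
\]
\end{conj}

For Hilbert schemes of surfaces, the cases that we know of in the literature concern two points. Schmidt \cite{Schmidt} counted quadratic points on projective spaces by summing over quadratic fields. Le Rudulier \cite{LeR} proved the conjecture for $\Hilb^2\PP^2$ and $\Hilb^2(\PP^1\times\PP^1)$. Balestrieri--Destagnol--Lyczak--Park--Rome \cite{BDLPR} treated non-split quadrics, and obtained $\tau(\Hilb^2X)$ in general from a sum of Tamagawa numbers over quadratic fields.

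Points of higher degree were counted on $\PP^1$ by Masser--Vaaler \cite{MV}, and on projective spaces of dimension larger than the degree by Gao \cite{Gao}, Widmer \cite{Widmer} and Guignard \cite{Guignard}. In the latter results the sum of the leading constants over all fields converges. On a surface the sum diverges, and one has to count in every field large enough to be near the limit of containing a point at all.

\subsection{Main results}
We settle the case of three points on a quadric. By Springer's theorem, a quadric without rational points has no points of odd degree, so that $\Hilb^3X(\Q)=\emptyset$. We may therefore assume that $X(\Q)\neq\emptyset$.

\begin{theorem}\label{thm:main}
Let $X/\Q$ be a smooth quadric surface with a rational point. Put $\rho=\rk\Pic X$ and $V=\Hilb^3X$. Let $\calU\subseteq V(\Q)$ consist of the closed points of degree $3$ no two of whose geometric points lie on a line of $X_{\overline\Q}$.
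\begin{enumerate}
\item[(a)] The complement of $\calU$ is thin. Moreover $\rk\Pic V=\rho+1$, $\Br V=\Br\Q$, $\beta(V)=1$ and $\alpha(V)=1/(2^{\rho+1}\rho!)$.
\item[(b)] Choose any adelic metric on $\omega_V^{-1}$, with height $H$ and Tamagawa measure $\tau$. For every continuous function $\varphi$ on $V(\Ad_\Q)$,
\[
\sum_{\substack{Z\in\calU\\H(Z)\le B}}\varphi(Z)
=\Big(\alpha(V)\int\varphi\,d\tau+o(1)\Big)B(\log B)^{\rho}.
\]
\end{enumerate}
In particular, Conjecture \ref{conj} holds for $V$.
\end{theorem}

Geometrically, $V$ compactifies $(\PGL_2\times\PGL_2)/S_3$. The stabiliser is disconnected and not normal, so $V$ lies outside the classes of equivariant compactifications treated by Takloo-Bighash--Tanimoto--Tschinkel \cite{TTT}. There is one rational orbit in $\calU$ for each cubic field.

The split case has an elementary formulation. Write $\mathrm M(x)$ for the Mahler measure of the minimal polynomial of $x$ over $\Z$.

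\begin{cor}\label{cor:pairs}
The number of pairs $(x,y)$ of cubic algebraic numbers with $\Q(x)=\Q(y)$ and $\mathrm M(x)\mathrm M(y)\le P$ is asymptotic to
\[
32(3\pi^2+16)\prod_p\Big(1-\frac1p\Big)^3
\Big(1+\frac3p+\frac9{p^2}+\frac{14}{p^3}+\frac9{p^4}+\frac3{p^5}+\frac1{p^6}\Big)\cdot P^2(\log P)^2.
\]
\end{cor}

\subsection{Generators of small height}
Let $K$ be a cubic field with $r_1$ real places, $r_2$ complex places and absolute discriminant $\Delta_K$. Put
\[
N_K(Y)=\#\{x\in K\setminus\Q:\mathrm M(x)^2\le Y\Delta_K^{1/2}\},\qquad
\kappa_K=\frac{4^{r_1}(4\pi)^{r_2}}{2\zeta_K(2)}\operatorname*{res}_{s=1}\zeta_K(s).
\]
Schanuel's theorem \cite{Schanuel} says that $N_K(Y)\sim\kappa_KY$ for fixed $K$. The inequality of Mahler and Silverman \cite{Silverman} says that $N_K(Y)=0$ unless $Y\gg1$. Poisson summation in $K$ gives a uniform asymptotic formula for $Y\ge\Delta_K^{1/2+\epsilon}$. On average we can allow $Y$ to grow arbitrarily slowly.

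\begin{theorem}\label{thm:schanuel}
Fix $\epsilon>0$. As $T,Y\to\infty$ with $Y\notin(T^{1/2-\epsilon},T^{1/2+\epsilon})$, we have
\[
\sum_{\substack{[K:\Q]=3\\ \Delta_K\le T}}\big(N_K(Y)-\kappa_KY\big)^2=o(TY^2).
\]
\end{theorem}

In the omitted interval we prove only the bound $O(TY^2)$. This is enough for Theorem \ref{thm:main}.

\subsection{Outline of the proof}
We write $X=\Res_{F/\Q}\PP^1$ for a quadratic \'etale algebra $F$. In \S\ref{s:prelim} we factor the height of a point over $K$ as $\Delta_K$ times an index, up to a bounded factor. In \S\ref{s:peyre} we compute Peyre's constant.

In \S\ref{s:single} we count the points of index at most $Y$ over one field. We obtain an asymptotic formula when $Y$ is large compared with $\Delta_K$. We also obtain an upper bound $M_KY$ for all $Y$, and in \S\ref{s:sums} we show that $M_K$ has bounded moments. This bound loses no logarithm, so we may discard any range of parameters of small logarithmic density.

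The main step is \S\ref{s:small}, which treats $Y\le\Delta_K^{1-\epsilon}$. A point of squarefree index $n$ is the image of a root of the binary cubic form $f$ of $K$ under a Hecke correspondence of level $n$. The branch of the correspondence is selected by a root of $f$ modulo $n$. We sum over $f$ first. The dual lattices are multiples of points on the twisted cubic, and this lets us take $n$ almost as large as the number of forms. The remaining sum is handled by equidistribution of Hecke points. The ranges are put together in \S\ref{s:proofs}.

\section*{Notation}
Throughout, $K$ is a cubic field and $F=\prod_{i=1}^\rho k_i$ is $\Q$, $\Q\times\Q$ or a quadratic field. We put $L=K\otimes F=\prod L_i$, where each $L_i=K\otimes k_i$ is a field, and $G=\Res_{F/\Q}\PGL_2$. A place of $F$ is a place of one of its factors.

For an \'etale $\Q$-algebra $E$ we write $\Delta_E$ for its absolute discriminant and $\zeta_E^*$ for the leading coefficient of $\zeta_E$ at $s=1$. A superscript $S$ removes the Euler factors above $S$. Haar measures on local fields are Lebesgue measure on $\R$, twice Lebesgue measure on $\mathbb C$, and otherwise give volume $1$ to the integers. Absolute values are the moduli of these measures. The relative height of $x=(x_0:x_1)$ over a number field $E$ is $H_E(x)=\prod_u\|x\|_u$, where $\|x\|_u=\max(|x_0|_u,|x_1|_u)$.

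A smooth function is locally constant in its non-archimedean variables. Implied constants may always depend on $F$.

\section{Preliminaries}\label{s:prelim}

\subsection{Local indices}
Let $w$ be a place of $F$ and let $C$ be a cubic \'etale $F_w$-algebra. A point $x\in\PP^1(C)$ has three images $x^{(1)},x^{(2)},x^{(3)}$ over $\overline{F_w}$. Let $\PP^1(C)^\circ$ be the set of points for which these are distinct. By Galois descent, $\PGL_2(F_w)$ acts simply transitively on it. The same definition and remark apply over global fields. Put
\[
q_w(x)=|\Delta_{C/F_w}|_w^{1/2}\prod_{i<j}\frac{\|x^{(i)}\|_w\|x^{(j)}\|_w}{|x^{(i)}\wedge x^{(j)}|_w}.
\]
Here and below, discriminant factors are omitted at infinite places. The function $q_w$ is proper on $\PP^1(C)^\circ$, and $q_w\gg1$.

Write $C=\prod C_u$ as a product of fields. The measure $\prod_u dx_u/\max(1,|x_u|_u)^2$ on $\PP^1(C)$ has total mass
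\[
\sigma_w=\begin{cases}\zeta_C(1)/\zeta_C(2)&\text{if $w$ is finite},\\
4^{r_1}(4\pi)^{r_2}&\text{if $C=\R^{r_1}\times\mathbb C^{r_2}$}.\end{cases}
\]
Let $\mu_w$ be the corresponding probability measure. Let $dg_w$ be the Haar measure on $\PGL_2(F_w)$ given by a generator of the invariant $3$-forms on $\PGL_2/\Z$. At a finite place it gives $\PGL_2(\calO_w)$ volume $1-Nw^{-2}$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] Each orbit map $g\mapsto gx$ carries $dg_w$ to $\sigma_wq_w\,d\mu_w$.
\item[(b)] If $w$ is finite, then
\[
\sum_{x\in\PGL_2(\calO_w)\backslash\PP^1(C)^\circ}q_w(x)^{-s}
=\frac{\zeta_C(s)}{\zeta_C(2s)}\,\frac1{1-Nw^{1-3s}}.
\]
\item[(c)] Suppose that $F_w=\Q_p$, and that $\theta\in\PP^1(C)^\circ$ is a root of a binary cubic form $f$ over $\Z_p$ whose cubic ring is maximal. Then $q_w(g\theta)=1$ if and only if $g\in\PGL_2(\Z_p)$. We have $q_w(g\theta)=p$ if and only if $g$ is represented by an integral matrix with determinant in $p\Z_p^\times$ whose kernel modulo $p$ is a root of $f$.
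\end{enumerate}
\end{lemma}

\begin{proof}
(a) The form
\[
dx^{(1)}\wedge dx^{(2)}\wedge dx^{(3)}\Big/\prod_{i<j}(x^{(i)}-x^{(j)})
\]
is symmetric and $\PGL_2$-invariant, and its modulus is $\sigma_wq_w\,d\mu_w$. Its pullback to $\PGL_2$ is left invariant, hence bi-invariant, hence independent of the geometric triple $x$. For the triple $(0,1,\infty)$ the orbit map is an isomorphism over $\Z$ onto the complement of the diagonals. The pullback is therefore a generator over $\Z$.

(b) The Delone--Faddeev correspondence over $\calO_w$ \cite{GL} attaches an order $R_x\subseteq C$ to the primitive form with root $x$. This identifies the orbits with the Gorenstein orders of $C$. Comparing discriminants gives $q_w(x)=[\calO_C:R_x]$. Every order is uniquely of the form $\calO_w+\pi^jR$ with $R$ Gorenstein, and has index $Nw^{2j}$ in $R$. By Datskovsky--Wright \cite{DW}, the series counting all orders by index is the right hand side multiplied by $(1-Nw^{-2s})^{-1}$.

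(c) By (b) there is one orbit of index $1$, and the orbits of index $p$ are as many as the roots of $f$ in $\PP^1(\mathbb F_p)$. Move such a root to $(0:1)$, so that $f=(a,b,c,d)$ with $p\mid d$. Then $\mathrm{diag}(1,p)\theta$ is a root of $(p^2a,pb,c,d/p)$. This form is primitive because $f$ is maximal, and its discriminant is $p^2\disc f$. Different roots give different cosets $\PGL_2(\Z_p)g$, so we have found all the orbits of index $p$.
\end{proof}

\subsection{The counting functions}
For $x=(x_i)\in\PP^1(L)^\circ$ put $q_i(x)=\prod_wq_w(x_i)$, where $w$ runs over the places of $k_i$. If $S$ is a set of places of $\Q$, then $q_{S,i}$ and $q_i^S$ are the parts of this product above $S$ and away from $S$. Omitting $i$ means taking the product over $i$. The product formula gives
\begin{equation}\label{eq:height}
\prod_iH_{L_i}(x_i)^2=d_K\,q(x),\qquad d_K=\Delta_L^{1/2}\Delta_F^{-3/2}.
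\end{equation}

From now on $S$ is finite, and contains $\infty$ and the primes ramified in $F$. Let $A=\prod_{v\in S}A_v$ be a cubic \'etale algebra over $\Q_S=\prod_{v\in S}\Q_v$. We write
\[
\sumA_K=\frac1{\#\Aut A}\sum_{(K,\iota)},
\]
where the last sum is over isomorphism classes of cubic fields equipped with an isomorphism $\iota\colon K\otimes\Q_S\to A$. We suppress $\iota$ from the notation. If $S$ is enlarged, then $\sum^A$ is the sum of the $\sum^{A'}$ over the finitely many algebras $A'$ extending $A$. When $\dim_\Q F=2$, the ratio $b_A=\Delta_K/d_K$ depends only on $A$.

Put $\calX_A=\PP^1(A\otimes F)^\circ$, with the probability measure $\mu_A=\prod_{w\mid S}\mu_w$. A \emph{test function} is a bounded continuous function $\varphi\colon\calX_A\to\R$. For $\bY=(Y_i)\in\R_{>0}^\rho$ we always write $Y=\prod Y_i$, and we define
\[
N_K(\varphi;\bY)=\sum_{\substack{x\in\PP^1(L)^\circ\\q_i(x)\le Y_i\ \forall i}}\varphi(x),\qquad
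E_K(\varphi;\bY)=\frac{N_K(\varphi;\bY)}Y-\kappa_K\,\mu_A(\varphi).
\]
The constant $\kappa_K$ and its truncation to $S$ are
\[
\kappa_K=\frac{\zeta_L^*}{2^\rho\Delta_F^{3/2}\zeta_L(2)}\prod_{w\mid\infty}\sigma_w,\qquad
\kappa_A=\frac{\zeta_F^{S,*}}{2^\rho\Delta_F^{3/2}}\prod_{w\mid S}\sigma_w.
\]
For $F=\Q$ this agrees with the introduction. For large $z$, let $S_z$ consist of $\infty$ and the primes up to $z$, and put $\kappa_K^{(z)}=\kappa_{K\otimes\Q_{S_z}}$.

\section{The Peyre constant of the Hilbert scheme}\label{s:peyre}

A smooth quadric with a rational point is isomorphic to $X=\Res_{F/\Q}\PP^1$, where $F$ is the quadratic algebra of its rulings. Thus $X(K)=\PP^1(L)$, and $\calU$ is the set of isomorphism classes of pairs $(K,x)$ with $x\in\PP^1(L)^\circ$. Let $V^\circ\subseteq V$ be the open set of reduced subschemes with three distinct images under each ruling.

\subsection{Geometric invariants}
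Recall that $\beta(V)=\#H^1(\Q,\Pic\overline V)$, and that for Picard rank $\rho+1$
\[
\alpha(V)=\frac1{\rho!}\int_{\mathrm{Eff}(V)^\vee}e^{\langle K_V,y\rangle}\,dy,
\]
where the lattice dual to $\Pic V$ has covolume $1$.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
A point of $V^\circ(\Q)\setminus\calU$ lifts to a rational point of the universal family. That family is geometrically irreducible of degree $3$ over $V^\circ$, so the complement of $\calU$ is thin.

Let $h_1,h_2$ be the classes on $\overline V$ induced by the rulings, and let $D_0$ be the divisor of non-reduced subschemes. By Fogarty \cite{Fogarty}, the classes $h_1,h_2,D_0/2$ form a basis of $\Pic\overline V$. This is a permutation module with $L$-function $\zeta(s)\zeta_F(s)$. Hence $\rk\Pic V=\rho+1$ and $\beta(V)=1$. Since $\overline V$ is rational, we also get $\Br V=\Br\Q$.

For $i=1,2$ let $D_i$ be the closure of the locus of reduced subschemes with two points on a line of the $i$-th ruling. The discriminant of the cubic form obtained by projection gives $4h_i=D_0+2D_i$. The Hilbert--Chow morphism is crepant \cite{Beauville}, so
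\[
-K_V=2h_1+2h_2=D_0+D_1+D_2.
\]
A pencil of degree $3$ divisors on a smooth conic in $\overline X$ meets $D_0$ and avoids $D_1$ and $D_2$. Next fix distinct $x_1,x_2,x_3$ and distinct $y_1,y_2,y_3$. As $\gamma$ moves in a general pencil of matrices, the subschemes $\{(\gamma x_j,y_j)\}_j$ trace out a curve which meets $D_1$ and avoids $D_0$ and $D_2$. There is a similar curve for $D_2$. Each of these three families covers $\overline V$, so $D_0,D_1,D_2$ generate the effective cone.

They span a sublattice of index $8$. In the non-split case the cone over $\Q$ is generated by $D_0$ and $D_1+D_2$, which span a sublattice of index $4$. The value of $\alpha(V)$ follows.
\end{proof}

\subsection{The Tamagawa measure}
The maximum norms define a Galois invariant metric on the anticanonical bundle of $\overline X=\PP^1\times\PP^1$. The product metric on $X^3$ descends to $\Sym^3X$ and pulls back to an adelic metric on $\omega_V^{-1}$. We use this metric until the end of \S\ref{s:proofs}. Its height at $(K,x)$ is \eqref{eq:height}. If $\omega_v$ are its local measures, then
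\[
\tau=\zeta_F^*\,\omega_\infty\prod_p(1-p^{-1})\,\zeta_{F,p}(1)^{-1}\omega_p .
\]

We decompose $\tau$ by means of Weil restrictions, as is done for two points in \cite[\S5]{BDLPR}. The related link between local mass formulas and Hilbert schemes is due to Wood--Yasuda \cite{WY}. Let $V_A\subseteq V^\circ(\Q_S)$ consist of the subschemes isomorphic to $\Spec A$. These sets partition $V(\Q_S)$ up to a null set. Let $\tau_A$ be the $\tau$-measure of the preimage of $V_A$ in $V(\Ad_\Q)$.

\begin{lemma}\label{lem:tamagawa}
The measure induced by $\tau$ on $V_A$ is the image of $\tau_A\mu_A$ under $\calX_A\to V_A$. Moreover
\[
\tau_A=2^\rho b_A\kappa_A\,\frac{\Pi^S}{\#\Aut A}\prod_{p\in S}(1-p^{-1})|\Delta_{A_p}|_p,
\]
where $\Pi^S$ is independent of $A$ and $\Pi^{S_z}\to1$ as $z\to\infty$.
\end{lemma}

\begin{proof}
The map $\PP^1(A_v\otimes F)^\circ\to V(\Q_v)$ is a covering of its image with group $\Aut A_v$. It comes from a twist of $X^3\to\Sym^3X$, which is \'etale over $V^\circ$ and respects the metrics. In affine coordinates on $(\PP^1)^6$, the modulus of $dx_1\wedge\dots\wedge dx_6$ is $|\Delta_{A_v\otimes F}|_v^{1/2}$ times Haar measure. Thus $\omega_v$ pulls back to a multiple of $\prod_{w\mid v}\mu_w$, and the image has volume
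\begin{equation}\label{eq:localvolume}
\frac{|\Delta_{A_v\otimes F}|_v^{1/2}}{\#\Aut A_v}\prod_{w\mid v}\sigma_w.
\end{equation}
For $p\notin S$ we have $|\Delta_L|_p^{1/2}=|\Delta_K|_p$. Hence
\[
\prod_{p\in S}|\Delta_{A_p\otimes F}|_p^{1/2}=b_A\Delta_F^{-3/2}\prod_{p\in S}|\Delta_{A_p}|_p.
\]
This gives the formula, with $\Pi^S$ the part outside $S$ of the convergent Euler product for $\tau(V)$.
\end{proof}

\section{Counting over a single cubic field}\label{s:single}

\subsection{An upper bound at all heights}
Let $I_E(y)$ count the ideals of norm at most $y$ in a number field $E$, and put
\[
M_K=\prod_i\,\sup_{y\ge1}\frac{I_{L_i}(y)}y.
\]
Clearly $M_K\ge1$ and $\kappa_K\ll M_K$. By a \emph{local orbit} we mean an orbit of $\PGL_2(\calO_w)$ on $\PP^1(K\otimes F_w)^\circ$ at a finite place $w$.

\begin{prop}\label{prop:upper}
Consider the points $x\in\PP^1(L)^\circ$ with $q_i(x)\le Y_i$ for all $i$. The following bounds are uniform in $K$ and $\bY$.
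\begin{enumerate}
\item[(a)] Let $\Sigma$ be a finite set of primes, and prescribe local orbits at all places above $\Sigma$, of total index $q_\Sigma$. Then $O(M_KY/q_\Sigma)$ of the points lie in these orbits, uniformly in $\Sigma$ and the orbits. In particular $N_K(1;\bY)\ll M_KY$.
\item[(b)] For $O(M_KY/z)$ of the points there is a prime $p>z$ with $q_p(x)\ge p^2$.
\item[(c)] For fixed $S$, the number of points with $q_S(x)>Q$ is $o(M_KY)$ as $Q\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:local}(b), the number of families of local orbits at the finite places of $k_i$, of total index at most $t$, is at most
\[
\sum_{\mathfrak c\subseteq\calO_{k_i}}N\mathfrak c\cdot I_{L_i}(t/N\mathfrak c^3)\le\zeta_{k_i}(2)\,t\sup_{y\ge1}I_{L_i}(y)/y.
\]
Let $\mathcal C(\bt)$ count the families for $F$ with indices at most $t_i$ which are as prescribed above $\Sigma$. Then $\mathcal C(\bt)\ll M_K\prod t_i/q_\Sigma$.

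Choose a compact neighbourhood $\Omega$ of $1$ in $G(\R)$ such that $\Omega^{-1}\Omega$ meets $\PGL_2(\calO_F)$ trivially, and such that its elements change each $q_{\infty,i}$ by a factor of at most $2$. Suppose that distinct points $x$ and $\gamma x$, with $\gamma\in G(\Q)$, have the same local orbits. The local actions are free, so $\gamma\in\PGL_2(\calO_F)$. Thus $\Omega x$ and $\Omega\gamma x$ are disjoint in $\PP^1(L\otimes\R)^\circ$. By Lemma \ref{lem:local}(a), the number of points in (a) with $q_\infty(x)>Q$ is therefore
\[
\ll\int_{q_\infty>Q/4}\mathcal C\big((2Y_i/q_{\infty,i})_i\big)\,q_\infty\,d\mu_\infty
\ll\frac{M_KY}{q_\Sigma}\,\mu_\infty\{q_\infty>Q/4\}.
\]
Taking $Q=0$ proves (a).

By Lemma \ref{lem:local}(b), the sum of $1/q_p$ over the choices of local orbits above $p$ converges, and its terms with $q_p\ge p^2$ add up to $O(p^{-2})$. Thus (a) implies (b). In (c), some $v\in S$ has $q_v(x)>Q^{1/\#S}$. We use the tail of this convergent sum if $v$ is finite, and the last display if $v=\infty$. There are only finitely many possibilities for $K\otimes\Q_S$, so the estimate is uniform.
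\end{proof}

We use this to pass to smooth weights. Define measures on $\calX_A\times\R_{>0}^\rho$ by
\[
\nu_{K,\bY}(\Theta)=\frac1Y\sum_{x\in\PP^1(L)^\circ}\Theta\big(x,(q_i^S(x)/Y_i)_i\big),\qquad
d\nu_A=q_S(x)\,d\mu_A(x)\,d\bt.
\]
Both are invariant under $\PGL_2(\Z)$, by Lemma \ref{lem:local}(a). Put $\mathcal D_{K,\bY}=\nu_{K,\bY}-\kappa_K\nu_A$.

\begin{lemma}\label{lem:smooth}
Let $0\le\varphi\le1$ be a test function and let $\eta>0$. There are smooth compactly supported functions $0\le\Theta^\pm\le2$, vanishing unless $t_iq_{S,i}(x)\le2$ for all $i$, such that for all $K$ and $\bY$
\[
\mathcal D_{K,\bY}(\Theta^-)-\eta M_K\le E_K(\varphi;\bY)\le\mathcal D_{K,\bY}(\Theta^+)+\eta M_K.
\]
\end{lemma}

\begin{proof}
We have $E_K(\varphi;\bY)=\mathcal D_{K,\bY}(\Theta_0)$, where $\Theta_0$ is $\varphi(x)$ times the indicator function of the region $t_iq_{S,i}(x)\le1$. Consider the part of this region on which $q_S(x)>Q$ or some $t_iq_{S,i}(x)<1/Q$. By Proposition \ref{prop:upper}(a) and (c), its measure for $\nu_{K,\bY}$ is $o(M_K)$ as $Q\to\infty$. The same holds for $\kappa_K\nu_A$. We may therefore multiply $\Theta_0$ by a continuous cutoff with compact support. The product is continuous outside a closed null set, so it lies between smooth functions whose $\nu_A$-integrals are arbitrarily close.
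\end{proof}

\subsection{Points of large height}

\begin{prop}\label{prop:large}
Suppose that $F$ is a field. Fix $A$, a test function $\varphi$ and $\epsilon>0$. Then $E_K(\varphi;Y)=o(M_K)$ as $Y\to\infty$, uniformly over the $K$ with $d_K\le Y^{1-\epsilon}$.
\end{prop}

\begin{proof}
Put $P=(d_KY)^{1/2}\le Y^{1-\epsilon/2}$, so that $\Delta_L\ll P^2$. Identify $L_S=L\otimes\Q_S$ with $A\otimes F$. For $x\in L$ let $\mathfrak b(x)$ be the part of its denominator prime to $S$. We claim that for $\psi\in C_c^\infty(L_S)$, $W\in C_c^\infty(\R_{>0})$ and $\eta>0$,
\begin{equation}\label{eq:schanuel}
\sum_{x\in L}\psi(x)W\Big(\frac{N\mathfrak b(x)}P\Big)
=\frac{\zeta_L^{S,*}P^2}{\zeta_L^S(2)\Delta_L^{1/2}}\int\psi(x)\,dx\int_0^\infty W(t)\,t\,dt+O(P^{1+\eta}).
\end{equation}

Let $\mathfrak d$ be the different and $\mu_L$ the M\"obius function of $L$. By M\"obius inversion and Poisson summation, the left hand side is
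\[
\sum_{\mathfrak e,\mathfrak c}\mu_L(\mathfrak e)\,W\Big(\frac{N\mathfrak c\mathfrak e}P\Big)\frac{N\mathfrak c}{\Delta_L^{1/2}}
\sum_{\xi\in\mathfrak c\mathfrak d^{-1}\calO_{L,S}}\widehat\psi(\xi),
\]
with $\mathfrak e$ and $\mathfrak c$ prime to $S$. The terms with $\xi=0$ involve the Dirichlet series $\zeta_L^S(s-1)/\zeta_L^S(s)$. On the line $\operatorname{Re}s=1+\eta$ this is $O(\Delta_L^{1/2}|s|^3)$ by convexity. Mellin inversion therefore gives the right hand side of \eqref{eq:schanuel}.

In the other terms we have $m_0\xi\in\mathfrak c\mathfrak d^{-1}$, for an integer $m_0$ depending only on $\psi$. By the divisor bound, each $\xi\neq0$ occurs for $O((\Delta_L(1+|\xi|))^\eta)$ ideals $\mathfrak c$, where $|\xi|$ is the archimedean length. The lattice $\calO_L$ has first minimum $\gg1$, so all successive minima of its dual $\mathfrak d^{-1}$ are $O(1)$. Hence $\mathfrak d^{-1}$ has $O(\Delta_L^{1/2}r^6)$ elements of length at most $r$, for $r\ge1$. As $\widehat\psi$ decays rapidly, these terms contribute
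\[
\ll\Delta_L^\eta\sum_{N\mathfrak e\ll P}P/N\mathfrak e\ll P^{1+3\eta}.
\]
Renaming $\eta$ proves \eqref{eq:schanuel}. Its error term is $o(Y)$ for small $\eta$.

Write $H_L(x)=H_S(x)N\mathfrak b(x)$. By \eqref{eq:height}, the variables $t=N\mathfrak b(x)/P$ and $t'=q^S(x)/Y$ satisfy $t^2H_S(x)^2=t'q_S(x)$. This change of variables does not depend on $K$ or $Y$. Since $dx=H_S(x)^2\prod_{w\mid S}\sigma_w\,d\mu_A$, it turns the measure in the main term of \eqref{eq:schanuel} into $Y\kappa_K\nu_A$.

Approximating by sums of products, we obtain $\mathcal D_{K,Y}(\Theta)=o(M_K)$ for every continuous $\Theta$ with compact support in $(\calX_A\cap L_S)\times\R_{>0}$. Every point of $\calX_A$ is moved into $L_S$ by $x\mapsto1/(x-c)$ for some $c\in\Z$. By $\PGL_2(\Z)$-invariance and a partition of unity, the estimate holds for all compactly supported continuous $\Theta$. Lemma \ref{lem:smooth} and linearity finish the proof.
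\end{proof}

\section{Summing the constants over cubic fields}\label{s:sums}

We use the Davenport--Heilbronn theorem with local conditions \cite{DH,BST,TT}:
\begin{equation}\label{eq:DH}
\sumA_{\Delta_K\le T}1\sim\frac T{2\,\#\Aut A}\prod_{p\in S}(1-p^{-1})|\Delta_{A_p}|_p\prod_{p\notin S}(1-p^{-3}).
\end{equation}
When only the splitting types at two primes $p,p'$ are prescribed, the error term is $O(T^{5/6}(pp')^2)$ by \cite[Theorem 1.3]{TT}. In the next proof, the passage from zero density estimates to short Euler products is a standard argument; see \cite{CK,Mine} for its use with cubic fields.

\begin{prop}\label{prop:moments}
\begin{enumerate}
\item[(a)] For each $\ell\ge1$ we have $\sum_{\Delta_K\le T}M_K^\ell\ll_\ell T$.
\item[(b)] We have $\kappa_K^{(z)}\ll M_K$ uniformly in $z$, and
\[
\lim_{z\to\infty}\limsup_{T\to\infty}\frac1T\sum_{\Delta_K\le T}\big|\kappa_K-\kappa_K^{(z)}\big|^2=0.
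\]
\end{enumerate}
\end{prop}

\begin{proof}
The quantities for $\Q\times\Q$ are the squares of those for $\Q$. It is thus enough to take $F$ to be a field, and to prove (a), the bound in (b), and convergence in probability. Convergence in mean square then follows from the moment bounds.

Let $a_E(n)$ count the ideals of norm $n$ in $E$. Put $\lambda_K(p)=a_L(p)-a_F(p)$ and $\Lambda_K(y,y')=\sum_{y<p\le y'}\lambda_K(p)/p$. For $p\nmid\Delta_F$ we have $\lambda_K(p)=a_F(p)(a_K(p)-1)$. The three unramified splitting types have densities in the ratio $1:3:2$, and the ramified types have density $O(1/p)$. So $\lambda_K(p)$ has mean $O(1/p)$, and for $p\neq p'$
\[
\sum_{\Delta_K\le T}\lambda_K(p)\lambda_K(p')\ll T/(pp')+T^{5/6}(pp')^2.
\]
It follows that
\begin{equation}\label{eq:primes}
\sum_{\Delta_K\le T}\Lambda_K(y,y')^2\ll T/y\qquad(2\le y\le y'\le T^{1/30}).
\end{equation}

(a) The multiplicative function $a_L$ is bounded by the divisor function $d_6$. The mean value bound of \cite[Theorem 01]{HT} therefore gives
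\[
I_L(y)\ll\frac y{\log y}\exp\sum_{p\le y}\frac{a_L(p)}p\ll y\exp\Lambda_K(1,y)\qquad(y\ge2).
\]
Let $W\ge0$ be smooth, equal to $1$ on $[0,1]$ and zero on $[2,\infty)$. By convexity, $\sum_{\mathfrak a}W(N\mathfrak a/y)=c_W\zeta_L^*y+O((y\Delta_L)^{1/2})$ with $c_W>0$. Taking $y=\Delta_L$ bounds $\zeta_L^*$ in terms of $I_L(2\Delta_L)$. The same formula then bounds $I_L(y)$ for $y\ge\Delta_L$. Thus
\[
M_K\ll\max_{1\le y\le2\Delta_L}\exp\Lambda_K(1,y).
\]

Put $y_j=2^{2^j}$. Let $J(K)$ be the largest $j$ with $y_{j+1}\le T^{1/30}$ and $|\Lambda_K(y_j,y_{j+1})|>2^{-j}$, or $0$ if there is none. By Mertens' theorem, $\Lambda_K(y,y')\ll1$ whenever $\log y'\ll\log y$. Since $\Delta_L\ll T^2$, we get $M_K\le e^{O(1+J(K))}$. By \eqref{eq:primes}, there are $O(4^jT/y_j)$ fields with $J(K)=j$. Summing over $j$ proves (a).

(b) We have $\zeta_F^{S_z,*}\ll1/\log z$ and
\[
\prod_{p\le z}\zeta_{L,p}(1)\ll\zeta_L(1+1/\log z)\ll M_K\log z.
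\]
Hence $\kappa_K^{(z)}\ll M_K$.

Discard the $O(T^{1/2})$ cyclic fields. For the others, $\zeta_L/\zeta_F$ is the Artin $L$-function $\zeta_K/\zeta$, multiplied by its twist by the character of $F$ if $F\ne\Q$. These factors are dihedral, so they are cuspidal on $\mathrm{GL}_2$ and satisfy the Ramanujan bound. They have conductor $O(T)$ and finitely many archimedean types, and each of the two determines $K$.

For such families, Kowalski--Michel \cite[Theorem 2]{KM} bound the total number of zeros in $[a,1]\times[-U,U]$ by $O(U^cT^{c(1-a)})$, for $a\ge3/4$, $U\ge2$ and some constant $c$. Take $U=(\log T)^3$ and fix $a<1$ close enough to $1$. For all but $O(T^{1/2})$ fields, this rectangle contains no zero. For those fields the Borel--Carath\'eodory theorem gives $\log(\zeta_L/\zeta_F)(s)\ll\log T$ when $\operatorname{Re}s\ge(1+a)/2$ and $|\operatorname{Im}s|\le U/2$. The truncated Perron formula then yields
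\[
\log\big(\kappa_K/\kappa_K^{(z)}\big)=\Lambda_K(z,T^{1/30})+O(1/z)+o(1).
\]
By \eqref{eq:primes} this tends to $0$ in probability as $T\to\infty$ and then $z\to\infty$.
\end{proof}

\begin{cor}\label{cor:sumconstants}
If $\dim_\Q F=2$, then $b_A\sumA_{\Delta_K\le T}\kappa_K\sim2^{-\rho-1}\tau_AT$.
\end{cor}

\begin{proof}
Apply \eqref{eq:DH} and Lemma \ref{lem:tamagawa} to each extension $A'$ of $A$ to $S_z$. Since $\sum_{A'}\tau_{A'}=\tau_A$, we get
\[
b_A\sumA_{\Delta_K\le T}\kappa_K^{(z)}\sim\frac{2^{-\rho-1}\tau_AT}{\Pi^{S_z}}\prod_{p>z}(1-p^{-3}).
\]
Now let $z\to\infty$ and use Proposition \ref{prop:moments}(b).
\end{proof}

\section{Points of small height}\label{s:small}

This section proves the counterpart of Proposition \ref{prop:large}.

\begin{theorem}\label{thm:small}
Fix $F$, $A$, a test function $\varphi$ and $\epsilon>0$. As $\min_iY_i\to\infty$ subject to $Y\le T^{1-\epsilon}$, we have
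\[
\sumA_{\Delta_K\le T}E_K(\varphi;\bY)=o(T).
\]
\end{theorem}

For squarefree $n$ we write $\delta(n)=\#\PP^1(\Z/n\Z)=\prod_{p\mid n}(p+1)$.

\subsection{Short vectors on the twisted cubic}
For $r=(r_0:r_1)\in\PP^1(\Z/n\Z)$, let $\mathcal L_r$ be the lattice of $h\in\Z^4$ congruent modulo $n$ to a multiple of $v(r)=(r_0^3,r_0^2r_1,r_0r_1^2,r_1^3)$. The binary cubic forms with $f(r)\equiv0\pmod n$ form a lattice of index $n$ in $\Z^4$, and its dual is $n^{-1}\mathcal L_r$.

\begin{lemma}\label{lem:dual}
Let $U,Y\ge1$ and $\eta>0$. The number of triples $(n,r,h)$ with $n\asymp Y$ squarefree, $r\in\PP^1(\Z/n\Z)$, $h\in\mathcal L_r$ and $0<|h|\le U$ is
\[
\ll_\eta U^\eta\big(U^4Y^{-1}+U^6Y^{-3}+UY\big).
\]
\end{lemma}

\begin{proof}
Write $h=eh'$ with $h'=(h_0,h_1,h_2,h_3)$ primitive, and put $n'=n/(e,n)$. Modulo $n'$ the vector $h'$ is a unit multiple of $v(r)$, so it determines $r$ modulo $n'$. Given $n$ and $h$, there are thus at most $\delta((e,n))\ll(e,n)^{1+\eta}$ choices of $r$. Moreover $n'$ divides the cross product
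\[
\mathbf m=(h_0,h_1,h_2)\times(h_1,h_2,h_3).
\]

If $\mathbf m=0$, then $h'=\pm v(s,t)$ for coprime integers $s,t$. This leaves $O((U/e)^{2/3})$ choices of $h'$. The contribution is
\[
\ll\sum_{e\le U}(U/e)^{2/3}\sum_{n\ll Y}(e,n)^{1+\eta}\ll U^{1+2\eta}Y.
\]

If $\mathbf m\ne0$, let $\mathbf a$ be a primitive vector proportional to it. Then $|\mathbf a|\ll(U/e)^2/n'\ll U^2/(eY)$, and $h'$ is orthogonal to $(\mathbf a,0)$ and $(0,\mathbf a)$. By Gauss's lemma, these two vectors span a primitive lattice. Its Gram determinant is
\[
|\mathbf a|^4-(a_0a_1+a_1a_2)^2\ge|\mathbf a|^4/2.
\]
Hence $h'$ lies in a lattice of rank $2$ and covolume $\gg|\mathbf a|^2$. Such a lattice has $O(1+U^2/(e|\mathbf a|)^2)$ primitive vectors of length at most $U/e$. Summing over $\mathbf a$ gives
\[
O\big(e^{-3}(U^4Y^{-1}+U^6Y^{-3})\big)
\]
choices of $h'$. Since $n$ divides $e\mathbf m$, there are $O(U^\eta)$ choices of $n$, and then $O(e^{1+\eta})$ choices of $r$. The sum over $e$ converges. Renaming $\eta$ completes the proof.
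\end{proof}

\subsection{Hecke correspondences}
Let $\fq=(\fq_i)$ run over the ideals of $\calO_F$ whose norm $n=\prod N\fq_i$ is squarefree and prime to $S$. Every $w\mid\fq$ has $F_w=\Q_p$ for some $p\mid n$. Put $\mathbf K^S=\prod_{w\nmid S}\PGL_2(\calO_w)$. Let $a_\fq$ have component $\mathrm{diag}(1,p)$ at each $w\mid\fq$ and $1$ elsewhere.

Let $\Gamma_\fq$ be the set of $\gamma\in G(\Q)$ whose component outside $S$ lies in $\mathbf K^Sa_\fq\mathbf K^S$. The kernels of $\gamma$ modulo the primes dividing $\fq$ define a point $r_\gamma\in\PP^1(\Z/n\Z)$. This point determines the coset $\mathbf K^S\gamma$ outside $S$.

The next lemma is a form of the equidistribution of Hecke points \cite{COU,GMO}.

\begin{lemma}\label{lem:hecke}
Let $h\in C_c(G(\Q_S))$. As $\min_iN\fq_i\to\infty$,
\[
\frac1{\delta(n)}\sum_{\gamma\in\Gamma_\fq}h(\gamma)
=\frac1{2^\rho\Delta_F^{3/2}\zeta_F^S(2)}\sum_\chi\chi(\fq)\int h(g)\chi(\det g)\prod_{w\mid S}dg_w+o(1).
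\]
Here $\chi$ runs over the finitely many Hecke characters of $F$ which are unramified outside $S$ and satisfy $\chi^2=1$. The estimate is uniform for $h$ in a compact family with a common compact support.
\end{lemma}

\begin{proof}
By approximation we may assume that $F$ is a field and $h$ is smooth. The function $\Phi(g)=\sum_{\gamma\in G(\Q)}(h\otimes1_{\mathbf K^S})(\gamma g)$ is continuous and compactly supported on $G(\Q)\backslash G(\Ad_\Q)$. The left hand side is $(\mathsf T_\fq\Phi)(1)$, where $\mathsf T_\fq$ is the normalised Hecke operator.

The Tamagawa measure of $\PGL_2$ over $F$ is $\Delta_F^{-3/2}\prod dg_w$, and its Tamagawa number is $2$. Hence the projection of $\Phi$ to the automorphic characters gives the stated main term.

Let $\Phi_0$ be the remainder. The adelic mixing theorem \cite{GMO} states that matrix coefficients tend to zero at infinity on the orthogonal complement of the automorphic characters. So $\mathsf T_\fq\Phi_0\to0$ weakly in $L^2$. These functions are $\mathbf K^S$-invariant. They are also equicontinuous under right translation by $G(\Q_S)$, which commutes with $\mathsf T_\fq$. Therefore they tend to zero pointwise.

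The left hand side defines positive measures that are uniformly bounded on compact sets, which gives the uniformity in $h$.
\end{proof}

\subsection{Averaging over binary cubic forms}
Let $\mathcal P_A$ be the set of pairs $(f,\theta)$ in which $f$ is an integral binary cubic form of non-zero discriminant, maximal at the primes in $S$, and $\theta\in\PP^1(A)^\circ$ is a root of $f$. We also regard $\theta$ as a point of $\calX_A$. For $\Theta\in C_c^\infty(\calX_A\times\R_{>0}^\rho)$ put
\[
\widetilde N(f,\theta)=\sum_\fq\sum_{\substack{\gamma\in\Gamma_\fq\\f(r_\gamma)\equiv0\ (n)}}\Theta(\gamma\theta,\bt_\fq),\qquad\bt_\fq=(N\fq_i/Y_i)_i.
\]
Let $e_p$ be the number of places of $F$ of degree one above $p$, and define
\[
\mathfrak S_S=\prod_{p\notin S}\frac{1+e_p(p+1)/p^2}{\zeta_{F,p}(1)\zeta_{F,p}(2)}.
\]
Then $\mathfrak S_{S_z}=1+O(1/z)$.

\begin{prop}\label{prop:forms}
Fix $\Theta$, and non-negative weights $u\in C_c^\infty(\PP^1(A_\infty)^\circ)$ and $W\in C_c^\infty(\R_{>0})$. In the range of Theorem \ref{thm:small},
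\[
\sum_{(f,\theta)\in\mathcal P_A}u(\theta_\infty)\,W\Big(\frac{|\disc f|}T\Big)
\Big(\frac{\widetilde N(f,\theta)}Y-\mathfrak S_S\,\kappa_A\,\nu_A(\Theta)\Big)=o(T).
\]
The same holds when the sum is restricted to irreducible $f$.
\end{prop}

\begin{proof}
For a function $g$ on $\PP^1(A)^\circ$ and a form $f\in\R^4\times\prod_{p\in S}\Z_p^4$, set
\[
\Psi_g(f)=W(|\disc f_\infty|)\sum_{f(\theta)=0}u(\theta_\infty)g(\theta)
\]
if each $f_p$ is maximal, and $\Psi_g(f)=0$ otherwise. This function has compact support, and it is smooth if $g$ is. The rule $\varpi(g)=\int\Psi_g(f)\,df$ defines a compactly supported measure $\varpi$. By Riemann summation, the total weight of $\mathcal P_A$ in the statement is $(\varpi(1)+o(1))T$.

Only $\theta$ in a fixed compact set occur. Hence the terms of $\widetilde N$ vanish unless $n\asymp Y$ and $\gamma$ lies in a fixed compact subset of $G(\Q_S)$. If two such $\gamma,\gamma'\in\Gamma_\fq$ have $r_\gamma=r_{\gamma'}$, then $\gamma'\gamma^{-1}$ lies in a fixed compact subset of $G(\Ad_\Q)$. So each pair $(\fq,r)$ accounts for $O(1)$ elements $\gamma$.

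Fix $\fq$ and $\gamma$, and take $g(\theta)=\Theta(\gamma\theta,\bt_\fq)$. The functions $\Psi_g$ have uniformly bounded derivatives, and they are periodic at the finite places with a common modulus prime to $n$. Poisson summation over the forms with $f(r_\gamma)\equiv0\pmod n$ shows that their contribution is
\[
\frac Tn\,\varpi(g)+O\Big(\frac Tn\,\#\{h\in\mathcal L_{r_\gamma}:0<|h|\le U\}+T^{-10}\Big),\qquad U=YT^{-1/4+\eta},
\]
for any fixed $\eta>0$. There are $O(n^\eta)$ ideals of norm $n$. By Lemma \ref{lem:dual}, the error terms add up to
\[
\ll\frac{T^{1+2\eta}}Y\Big(\frac{U^4}Y+\frac{U^6}{Y^3}+UY\Big)+1
\ll T^{1+8\eta}Y\Big(\frac YT+T^{-1/4}\Big).
\]
This is $o(TY)$ when $\eta$ is small in terms of $\epsilon$.

The main terms add up to
\[
T\int\sum_\fq\frac1n\sum_{\gamma\in\Gamma_\fq}\Theta(\gamma\theta,\bt_\fq)\,d\varpi(\theta).
\]
We apply Lemma \ref{lem:hecke} to the inner sum, uniformly in $\theta$ and $\bt_\fq$. It remains to sum $\chi(\fq)\delta(n)/n$ against a smooth weight in $\bt_\fq$. The generating series of this function, in variables $s_i$, is $\prod_iL^S(s_i,\chi_i)$ times an Euler product that converges absolutely when every $\operatorname{Re}s_i>1/2$. For $\chi=1$, the value of that product at $(1,\dots,1)$ is $\mathfrak S_S\zeta_F^S(2)$. Every $Y_i$ tends to infinity, so Mellin inversion gives, for $\phi\in C_c^\infty(\R_{>0}^\rho)$,
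\[
\frac1Y\sum_\fq\frac{\chi(\fq)\delta(n)}n\phi(\bt_\fq)\longrightarrow
\begin{cases}\mathfrak S_S\,\zeta_F^S(2)\,\zeta_F^{S,*}\int\phi\,d\bt&\text{if }\chi=1,\\0&\text{otherwise.}\end{cases}
\]
By Lemma \ref{lem:local}(a), the main terms therefore total $TY(\varpi(1)\mathfrak S_S\kappa_A\nu_A(\Theta)+o(1))$. This proves the first assertion.

The forms that occur have coefficients $O(T^{1/4})$, and $O(T^{3/4+\eta})$ of them are reducible. A form of content $c$ has $O(n^\eta(n,c))$ roots modulo a squarefree $n$. Hence $\widetilde N(f,\theta)\ll T^{3\eta}Y$ for every $f$, and the reducible forms contribute $o(T)$.
\end{proof}

\subsection{From forms to fields}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We may assume that $0\le\varphi\le1$. A pair $(f,\theta)\in\mathcal P_A$ with $f$ irreducible determines a field $K$, an isomorphism $\iota$, and an order $R\subseteq K$ of index $m$ prime to $S$. We have $|\disc f|=m^2\Delta_K$. The pairs that give a fixed $(K,\iota,R)$ are the $(\pm f,\theta)$ with $\theta$ in a single orbit of $\PGL_2(\Z)$.

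Fix $u$ whose sum over each such orbit is at most $1$, and write $u^\sharp(K)$ for this sum when $R=\calO_K$. Fix $0\le W\le1$ supported in $(0,1]$. We first prove that
\begin{equation}\label{eq:weighted}
\sumA_Ku^\sharp(K)\,W(\Delta_K/T)\,E_K(\varphi;\bY)=o(T).
\end{equation}

Enlarge $S$ to $S_z$. For each extension $A'$ of $A$, let $\Theta$ be one of the two functions given by Lemma \ref{lem:smooth} for $\eta=1/z$. We apply Proposition \ref{prop:forms} to the irreducible forms and sum over $A'$. In the following estimates the implied constants do not depend on $z$.

Suppose that $m=1$. The primes outside $S_z$ are unramified in $F$, so $f$ stays maximal above them. By Lemma \ref{lem:local}(b) and (c), $\widetilde N(f,\theta)$ is the part of $Y\nu_{K,\bY}(\Theta)$ which comes from points with $q^{S_z}(x)$ squarefree. Proposition \ref{prop:upper}(b) and the bound $\nu_{A'}(\Theta)\le8$ give
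\[
\frac{\widetilde N(f,\theta)}Y-\mathfrak S_{S_z}\kappa_{A'}\nu_{A'}(\Theta)
=\mathcal D_{K,\bY}(\Theta)+O\Big(\frac{M_K}z+\big|\kappa_K-\kappa_K^{(z)}\big|\Big).
\]

Suppose that $m>1$, so that $m>z$. Fix the part $\fq'$ of $\fq$ above the primes dividing $m$, of norm $n'$ say, and fix $r_\gamma$ modulo $n'$. This determines the local orbits of $\gamma\theta$ at all places above $m$. By Lemma \ref{lem:local}(c) and the support of $\Theta$, the part of $q_i(\gamma\theta)$ away from $m$ is at most $2Y_i/N\fq'_i$. Proposition \ref{prop:upper}(a) bounds the number of such $\gamma$ by $O(M_KY/n')$. Hence
\[
\frac{\widetilde N(f,\theta)}Y\ll M_K\sum_{\fq'}\frac{\delta(n')}{n'}\le4^{\omega(m)}M_K.
\]
The subtracted term is $O(M_K)$ as well. By the formula of Datskovsky--Wright, $K$ has at most $c(m)$ orders of index $m$, where $\sum c(m)m^{-s}=\zeta(s)^3\zeta(2s)\zeta(3s-1)$. By Proposition \ref{prop:moments}(a), all the terms with $m>1$ contribute
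\[
\ll\sum_{m>z}c(m)4^{\omega(m)}\sum_{\Delta_K\le T/m^2}M_K\ll Tz^{-1/2}.
\]

Using both inequalities of Lemma \ref{lem:smooth}, we find that the left hand side of \eqref{eq:weighted} is
\[
o(T)+O\Big(Tz^{-1/2}+\sum_{\Delta_K\le T}\big|\kappa_K-\kappa_K^{(z)}\big|\Big)
\]
for each fixed $z$. Letting $z\to\infty$ proves \eqref{eq:weighted}, by Proposition \ref{prop:moments}(b).

It remains to remove the weights. The shape of $\calO_K$ is the image of $\theta_\infty$ under an equivariant map from the $\PGL_2(\R)$-torsor $\PP^1(A_\infty)^\circ$ to the hyperbolic plane. Such a map is proper. By Terr's theorem \cite{Terr,BH}, the shapes of cubic fields are equidistributed for the hyperbolic probability measure on the modular surface.

Given $\eta>0$, we can therefore choose $u$ and $W$ so that, for large $T$, we have $u^\sharp(K)W(\Delta_K/T)=1$ for all but $\eta T$ of the fields with $\Delta_K\le T$. Since $E_K\ll M_K$, the remaining fields contribute $O(\eta^{1/2}T)$ by the Cauchy--Schwarz inequality. Let $\eta\to0$.
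\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Combining the two ranges}
Fix $\epsilon>0$. We call $(T,\bY)$ \emph{generic} if
\[
\Big|\frac{\log Y_i}{\log T}-\frac{[k_i:\Q]}2\Big|\ge\epsilon\qquad\text{for all }i.
\]

\begin{prop}\label{prop:generic}
Fix $A$ and a test function $\varphi$. Let $T$ and all the $Y_i$ tend to infinity through generic values.
\begin{enumerate}
\item[(a)] If $F=\Q$, then $\sumA_{\Delta_K\le T}E_K(\varphi;Y)^2=o(T)$.
\item[(b)] If $\dim_\Q F=2$, then $\sumA_{\Delta_K\le T}E_K(\varphi;\bY)=o(T)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Here $d_K=\Delta_K^{1/2}$. If $Y\ge T^{1/2+\epsilon}$, we use Propositions \ref{prop:large} and \ref{prop:moments}(a). If $Y\le T^{1/2-\epsilon}$, we use the identity
\[
E_K(\varphi;Y)^2=E_K(\varphi\otimes\varphi;(Y,Y))-2\mu_A(\varphi)\,\kappa_K\,E_K(\varphi;Y),
\]
in which the first term on the right refers to the algebra $\Q\times\Q$. Its sum is $o(T)$ by Theorem \ref{thm:small}. In the second term we replace $\kappa_K$ by $\kappa_K^{(z)}$, which is constant on each extension $A'$ of $A$ to $S_z$. The resulting sum is $o(T)$, again by Theorem \ref{thm:small}. By Proposition \ref{prop:moments}, the cost of the replacement is an arbitrarily small multiple of $T$ when $z$ is large.

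(b) If $F$ is a field, then $d_K\asymp\Delta_K$, and the two ranges are covered by Proposition \ref{prop:large} and Theorem \ref{thm:small}. If $F=\Q\times\Q$, then
\[
E_K(\varphi_1\otimes\varphi_2;\bY)\ll M_K\big(|E_K(\varphi_1;Y_1)|+|E_K(\varphi_2;Y_2)|\big).
\]
So (a) and the Cauchy--Schwarz inequality give the claim for products. A general test function is continuous outside a closed null subset of $\PP^1(A)^2$. It therefore lies between two finite sums of products whose integrals are arbitrarily close, and the claim follows.
\end{proof}

Theorem \ref{thm:schanuel} is part (a) with $S=\{\infty\}$ and $\varphi=1$. The bound $O(TY^2)$ for all $Y$ follows from Propositions \ref{prop:upper}(a) and \ref{prop:moments}(a).

\subsection{Proof of Theorem \ref{thm:main}(b)}
We begin with the metric of \S\ref{s:peyre}. It is enough to treat a continuous $\varphi\ge0$ on $V(\Q_S)$. Its pullback $\varphi_A$ to $\calX_A$ is a test function. By \eqref{eq:height}, the points of $\calU$ lying in $V_A$ contribute
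\[
\mathcal N_A(B)=\sumA_K\ \sum_{\substack{x\in\PP^1(L)^\circ\\ \Delta_Kq(x)\le b_AB}}\varphi_A(x).
\]
Put $C_A=2^{-\rho-1}\tau_A\mu_A(\varphi_A)$. By Lemma \ref{lem:tamagawa} and the value of $\alpha(V)$, we must show that
\begin{equation}\label{eq:goal}
\mathcal N_A(B)=\big(C_A/\rho!+o(1)\big)B(\log B)^\rho.
\end{equation}

Fix a small $\eta>0$. Divide the points into cells according to $\Delta_K\in(T,e^\eta T]$ and, if $\rho=2$, also according to $q_1(x)\in(Y_1,e^\eta Y_1]$. Here $T$ and $Y_1$ run over the integral powers of $e^\eta$. Define $Y_\rho$ by $TY=b_AB$. Within a cell, the height condition implies $q_\rho(x)\le Y_\rho$, and it is implied by $q_\rho(x)\le e^{-2\eta}Y_\rho$.

Since $\Delta_K\ge1$ and $q_i(x)\gg1$, we need only consider the cells with $T,Y_i\gg1$. Their number is
\[
\big(1/\rho!+o(1)\big)(\eta^{-1}\log B)^\rho.
\]
Each contributes $O(B)$, by Propositions \ref{prop:upper}(a) and \ref{prop:moments}(a).

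Call a cell good if $T\ge B^\epsilon$, every $Y_i\ge B^\epsilon$, and $(T,\bY)$ is generic. For large $B$, all but a proportion $O(\epsilon)$ of the cells are good. We apply Proposition \ref{prop:generic}(b), with $\epsilon/2$, and Corollary \ref{cor:sumconstants} at the corners of a good cell. Taking differences shows that the cell contributes
\[
\big(1+O(\eta)\big)C_A\eta^\rho B+o(B),
\]
uniformly over the good cells. Now let $B\to\infty$, then $\epsilon\to0$, and finally $\eta\to0$. This proves \eqref{eq:goal}.

Any other adelic metric has height $\phi H$ and Tamagawa measure $\phi^{-1}\tau$, for a positive continuous function $\phi$ on some $V(\Q_S)$. We apply the result just proved to a partition of unity on whose supports $\phi$ is almost constant, as in \cite[\S3]{Peyre}. This gives the theorem in general.\qed

\subsection{Proof of Corollary \ref{cor:pairs}}
Take $F=\Q\times\Q$. Each point of $\calU$ gives three pairs $(x,y)$ and has height $(\mathrm M(x)\mathrm M(y))^2$. The number of pairs is therefore asymptotic to $\frac3{16}\tau(V)P^2(2\log P)^2$. By \eqref{eq:localvolume},
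\[
\omega_\infty(V(\R))=\tfrac16\cdot4^6+\tfrac12(16\pi)^2=\tfrac{128}3(3\pi^2+16).
\]
At a prime $p$, put $t=1/p$. By Serre's mass formula, the weights $|\Delta_{A_p}|_p/\#\Aut A_p$ add up to $t$ over the partially ramified algebras and to $t^2$ over the totally ramified ones. Hence
\begin{align*}
\omega_p(V(\Q_p))&=\tfrac16(1+t)^6+\tfrac12(1+t)^2(1+t^2)^2+\tfrac13(1+t^3)^2+t(1+t)^4+t^2(1+t)^2\\
&=1+3t+9t^2+14t^3+9t^4+3t^5+t^6.
\end{align*}
The convergence factor is $(1-t)^3$, and the stated constant follows.\qed

\end{document}
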